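\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}

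\begin{document}

\title[Homology of Chevalley groups and finite presentability]
{On the homology of Chevalley groups over finitely generated rings
and finite presentability}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the $r$-th homology of a Chevalley group of rank $r$ has
infinite rank over every finitely generated ring of Krull dimension at
least three. The classes come from tori, and they are detected by a
specialization homomorphism attached to a valuation. In particular,
$SL_3(\Z[x^{\pm1},y^{\pm1}])$ is not finitely presented. The same
classes show that the automorphism group of the free metabelian group
of rank $n\geq 3$ is not of type $FP_{n-2}$. The question whether these
groups are finitely presented for $n>3$ therefore has a negative answer
for $n=4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
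\label{sec:intro}

This paper is about finiteness properties of Chevalley groups over
finitely generated commutative rings. Throughout, $G$ is a simply
connected Chevalley--Demazure group scheme whose root system is
irreducible of rank $r\geq1$. For rings of $S$-integers the picture is
complete. The group $G(\mathcal{O}_S)$ is of type $FP_\infty$ in the
number field case \cite{borel:serre}, and in the function field case it
is of type $FP_m$ exactly for $m<r|S|$, cf.\ \cite{bw:arith,bkw}. For
these rings, any given property $FP_m$ can thus be achieved by inverting
finitely many elements.

Much less is known in higher dimension. For polynomial rings, $SL_3(J[t])$
is not finitely presented for any domain $J$ \cite{km:presenting}, the
second homology of rank two groups is not homotopy invariant
\cite{wendt}, and $SL_n(\Z[t])$ is not of type $FP_{n-1}$ \cite{bmw}. The
proofs use that $t$ is not invertible. For Laurent polynomial rings over
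$\Z$, the group $SL_n$ is finitely generated if $n\geq3$ \cite{suslin},
and the negative results known to us concern $SL_2$. The group
$SL_2(\Z[t^{\pm1}])$ has an obstruction in degree two
\cite{km:ia,bw:laurent,knudson}. Non-elementary matrices over Laurent
polynomial rings were found by Bachmuth and Mochizuki \cite{bm:laurent},
see also the recent paper \cite{ionin:semidetnov}. Abramenko
\cite{abramenko} proved that no finitely generated group lies between
$SL_2(R)$ and $SL_2(\Frac R)$ when $R=R_0[s,t]$ for a finitely generated
domain $R_0$ with infinitely many non-associate primes. One may then ask
whether, for general $G$, inverting elements improves the finiteness
properties as it does in dimension one. The first test case is the finite
presentability of $SL_3$ over Laurent polynomial rings.

The same difficulty lies behind a problem in combinatorial group theory.
Let $\Phi_n$ be the free metabelian group of rank $n$. Bachmuth and
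Mochizuki showed that $\Aut(\Phi_3)$ is not finitely generated
\cite{bm:three}, whereas $\Aut(\Phi_n)$ is finitely generated for $n>3$
\cite{bm:four}. Whether it is finitely presented for $n>3$ is one of the
problems on metabelian groups in the list \cite{bms}. Our main result is
the following; Theorems \ref{thm:homology} and \ref{thm:metabelian} give
more detailed statements. We write $G(R,I)$ for the kernel of
$G(R)\to G(R/I)$.

\begin{mainthm}
\label{thm:main}
\begin{enumerate}
\item Let $R$ be a finitely generated commutative ring of Krull dimension
at least $3$. Then $H_r(G(R),\Z)$ has a free abelian direct summand of
infinite rank.
\item Suppose in addition that $R$ is contained in a field $\Omega$, and
let $I$ be a non-zero ideal of $R$. Then no group $\Gamma$ with
$G(R,I)\subseteq\Gamma\subseteq G(\Omega)$ is of type $FP_r$.
\item For $n\geq3$, the group $\Aut(\Phi_n)$ is not of type $FP_{n-2}$.
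In particular, $\Aut(\Phi_4)$ is not finitely presented.
\end{enumerate}
\end{mainthm}

Our use of valuations parallels that of Hutchinson and Wendt \cite{hw}. They show
that $H_3(SL_2(k),\Z)$ is too large to agree with its
$\mathbb{A}^1$-invariant version, using the specialization homomorphisms
of \cite{hutchinson}. Each valuation gives a homomorphism on unstable
homology. Over a global field, a given class is seen by finitely many
places only, while infinitely many places see some class. We run an analogous
argument with one valuation, and the role of the places is taken by the
codimension two points on its divisor. The pre-Bloch groups are replaced
by the free abelian group on the orbits of chambers in the Bruhat--Tits
building. A vertex of the building extends the trivial bundle across the
divisor, and the extension may fail to be locally free in codimension
three. This is where the hypothesis on the dimension enters. For part
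(3) we have, as in \cite{hw}, a group of outer automorphisms acting on
the homology, and the specializations violate a constraint on this
action.

Several other ideas in the proof have precedents. In rank one, the use of
Cohn's matrix \cite{cohn} on a tree goes back to
\cite{bm:laurent,abramenko}. Tori over a polynomial ring which act
cocompactly on an apartment are used in \cite{bmw}. Church, Farb and
Putman \cite{cfp} detect apartments by module invariants of their
vertices, and proving that a cycle is non-zero by showing that all
contributions have the same sign is familiar from \cite{mr}. What is new
here is a torus whose apartment has prescribed non-integral strips in $r$
independent directions. Two strips of different widths in each direction
rule out cancellation.

Part (2) has a consequence for a question of Rapinchuk, cf.\ \cite{rss}
and \cite{abramenko}, who asked whether $G(R)$ lies in a finitely
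generated subgroup of $G(\Frac R)$. For $SL_2$ the answer is negative
over every finitely generated domain of dimension at least $3$.

The method has two limitations. It gives nothing for rings of dimension
two, such as $\Z[t^{\pm1}]$, and it gives only upper bounds for the
finiteness length. These bounds are attained for $SL_3$ over Laurent
polynomial rings and for $\Aut(\Phi_4)$. We do not decide whether they
are attained for $r\geq3$, nor whether $\Aut(\Phi_n)$ is finitely
presented for $n\geq5$.

\emph{Structure of the paper:} Section \ref{sec:def} introduces the
integral part of the building at a point of a divisor, and Section
\ref{sec:rankone} computes it in rank one. The specialization
homomorphism and a non-vanishing criterion are the subject of Section
\ref{sec:spec}. In Section \ref{sec:torus} we construct the torus. Parts
(1) and (2) of Theorem \ref{thm:main} are proved in Section
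\ref{sec:failure}, and part (3) in Section \ref{sec:metabelian}. Section
\ref{sec:cot} relates our classes to $\mathbb{A}^1$-invariant homology.

\section{Buildings over a divisor: definitions}
\label{sec:def}

In this section, we fix notation and attach a subcomplex of the building
to each codimension two point of a divisor. All rings are commutative,
and homology has integer coefficients.

\subsection{Divisors and their points}

\begin{definition}
A \emph{regular divisor} is a pair $(A,\pi)$, where $A$ is a noetherian
domain and $\pi\neq0$ is an element such that $A/\pi A$ is a regular
domain. A \emph{point} of $(A,\pi)$ is a prime ideal $\fn\ni\pi$ with
$\dim A_\fn=3$.
\end{definition}

Let $v$ be the $\pi$-adic valuation of $\Frac A$, let $K$ be the
completion, and let $\fo\subset K$ be the valuation ring. For a point
$\fn$, let $O=O_\fn$ be the $\pi$-adic completion of $A_\fn$ and put
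$B=B_\fn=O[1/\pi]$. Since $O/\pi O=A_\fn/\pi A_\fn$ is regular of
dimension $2$, the local ring $O$ is regular of dimension $3$. The map
$O/\pi O\to\fo/\pi\fo$ is injective. Hence
\[
A[1/\pi]\subseteq B\subseteq K\qquad\text{and}\qquad
B\cap\pi^i\fo=\pi^iO\quad\text{for all } i\in\Z.
\]

\subsection{Review of Bruhat--Tits buildings}
\label{sub:review}

We use the following standard facts, cf.\ \cite{bt}. Let $T\subseteq G$
be the split maximal torus, and let $T^\ad\subseteq G^\ad$ be the adjoint
versions. The building $X$ of $G(K)$ is a contractible simplicial complex
of dimension $r$ on which $G^\ad(K)$ acts. The group $G(K)$ is transitive
on the chambers, with open stabilizers. The standard apartment is
$\cA_0=X_*(T)\otimes\R$, and its walls are the integer level sets of the
roots. We choose signs so that, for a cocharacter $\nu$, the element
$\nu(\pi)$ translates by $\nu$. The root element $e_\alpha(b)$ then fixes
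the half-apartment $\alpha\leq v(b)$. The stabilizer of $z\in\cA_0$ in
$G(K)$ is generated by $T(\fo)$ and the root elements fixing $z$. Points
of $\cA_0$ which are conjugate under $G(K)$ are conjugate under the
affine Weyl group.

Let $V$ be a $G$-module which is free of finite rank over $\Z$, with
weight spaces $V_\chi$. For $z\in\cA_0$ and $c\in\R$ put
\[
V_{z,c}=\bigoplus_\chi\pi^{\lceil c+\chi(z)\rceil}\fo\otimes V_\chi .
\]
This lattice is stable under the above generators of the stabilizer of
$z$, and the assignment is equivariant for the normalizer of $T$. So
$V_{gz,c}=gV_{z,c}$ defines a lattice for every point of $X$.

For $SL_n$, the vertices of $X$ are the homothety classes of
$\fo$-lattices in $K^n$. A basis $\varepsilon_1,\dots,\varepsilon_n$
determines the apartment with vertices
$\bigoplus_i\pi^{m_i}\fo\varepsilon_i$. We write $\cT$ for the tree of
$SL_2$. Its standard apartment is $\R$, where $i\in\Z$ stands for
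$\pi^i\fo\oplus\fo$.

\subsection{Integral points of the building}

\begin{definition}
Let $\fn$ be a point of $(A,\pi)$. We put $X_\fn=G(B_\fn)\cdot\cA_0$ and
call the elements of this subcomplex \emph{integral at $\fn$}. An
$\fo$-lattice $L\subset K^d$ is \emph{free at $\fn$} if $L\cap B_\fn^d$ is
a free $O_\fn$-module.
\end{definition}

Freeness is preserved by homotheties and by $GL_d(B_\fn)$.

\begin{lemma}
\label{lem:integral}
\begin{enumerate}
\item The subcomplex $X_\fn$ is stable under $G^\ad(B_\fn)$.
\item For each chamber $C$ there is $a\in A\setminus\pi A$ such that
$C\subseteq X_\fn$ for all points $\fn$ not containing $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The multiplication map $G\times T^\ad\to G^\ad$ is a $T$-torsor. The
ring $B$ is factorial, so $T$-torsors over $B$ are trivial. Thus every
element of $G^\ad(B)$ is the product of an element coming from $G(B)$ and
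an element of $T^\ad(B)$. The latter preserves $\cA_0$, and so
$X_\fn=G^\ad(B)\cdot\cA_0$.

(2) As $G(K)$ is generated by root elements, $G(\Frac A)$ is dense in it.
Hence $C\subseteq g\cA_0$ for some $g\in G(\Frac A)$. Choose
$a\in A\setminus\pi A$ with $g\in G(A[1/\pi a])$.
\end{proof}

\section{Buildings over a divisor: computations in rank one}
\label{sec:rankone}

In this section, we fix a point $\fn$. We first compare integrality in$X$ with integrality in the tree of a root subgroup, and then determine
the integral part of one particular ray in the tree. For a root $\alpha$,
let $\iota_\alpha:SL_2\to G$ be the corresponding homomorphism.

\begin{lemma}
\label{lem:root}
Let $m\in SL_2(K)$ and $z_0\in\cA_0$. Put $z=\iota_\alpha(m)z_0\in X$ and
$\bar z=m\cdot\alpha(z_0)\in\cT$.
\begin{enumerate}
\item If $\bar z\in\cT_\fn$, then $z\in X_\fn$.
\item If $z\in X_\fn$, then all vertices of the smallest closed simplex
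containing $\bar z$ are free at $\fn$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\bar z=m'\zeta$ with $m'\in SL_2(B)$ and $\zeta\in\R$. The
affine Weyl group has representatives in $SL_2(B)$, so we may assume
$\zeta=\alpha(z_0)$. Then $m'^{-1}m$ fixes $\alpha(z_0)$. The generators
of this stabilizer are mapped by $\iota_\alpha$ to elements fixing $z_0$.
Therefore $z=\iota_\alpha(m')z_0\in X_\fn$.

(2) Choose a base of the root system containing $\alpha$. Let $V$ be the
Weyl module over $\Z$ of the fundamental weight $\chi$ with
$\langle\chi,\alpha^\vee\rangle=1$. The weights of $V$ in $\chi+\Z\alpha$
are $\chi$ and $\chi-\alpha$. So $W=V_\chi\oplus V_{\chi-\alpha}$ is the
standard representation of $SL_2$, and the sum $W'$ of the other weight
spaces is an $SL_2$-stable complement. This gives
\[
V_{z,c}=mW_{z_0,c}\oplus mW'_{z_0,c}.
\]
If $z\in X_\fn$, then $V_{z,c}\cap(V\otimes B)$ is a free $O$-module, as
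one sees by moving $z$ into $\cA_0$. Its direct summand
$mW_{z_0,c}\cap(W\otimes B)$ is then free as well. As $c$ varies, the
difference $\lceil c+\chi(z_0)\rceil-\lceil c+\chi(z_0)-\alpha(z_0)\rceil$
takes the values $\lfloor\alpha(z_0)\rfloor$ and
$\lceil\alpha(z_0)\rceil$. So the lattices $mW_{z_0,c}$ represent the
vertices in question.
\end{proof}

\begin{lemma}
\label{lem:cohn}
Let $\pi,x,y$ be a system of parameters of $O$, and let
$\tau\in\pi^dO^\times$ with $d\geq1$. Put
\[
\gamma=\begin{pmatrix}\tau+xy\\x^2\end{pmatrix},\qquad
L_i=\fo\gamma+\pi^i\fo^2\quad(i\geq0).
\]
Then $L_i$ is not free at $\fn$ for $0<i<2d$. The vertex $[L_0]$ and the
ray through the vertices $[L_i]$, $i\geq2d$, are contained in $\cT_\fn$.
\end{lemma}

\begin{proof}
Note that $v(x)=v(y)=0$. The vector $\gamma$ is the first column of
Cohn's matrix
\[
\mathsf{c}=\begin{pmatrix}\tau+xy&-y^2\\x^2&\tau-xy\end{pmatrix}
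=\tau+\xi\cdot(x,-y),\qquad \xi=\begin{pmatrix}y\\x\end{pmatrix}.
\]
Its determinant is $\tau^2$, so $\mathsf{c}\in GL_2(B)$ and
$\mathsf{c}L_0=L_{2d}$. For $i\geq2d$ we get
$L_i=\mathsf{c}(\fo\oplus\pi^{i-2d}\fo)$, which proves the second
assertion.

Let $0<i\leq d$. Then $\gamma\equiv x\xi$ modulo $\pi^i$, and therefore
\[
L_i=\fo\xi+\pi^i\fo^2=\{(l_1,l_2)\in\fo^2: xl_1-yl_2\in\pi^i\fo\}.
\]
So $L_i\cap B^2$ is isomorphic to the kernel of
$(x,-y,\pi^i):O^3\to O$. This kernel is not free, because
$O/(x,y,\pi^i)$ has projective dimension $3$.

Finally, $\tau^{-1}\mathsf{c}\in SL_2(B)$ preserves
$L_d=\fo\xi+\tau\fo^2$ and maps $[L_0]$ to $[L_{2d}]$. Since $\cT$ is a
tree, it maps $[L_i]$ to $[L_{2d-i}]$ for $0\leq i\leq d$. This settles
the remaining values of $i$.
\end{proof}

\section{Specialization homomorphisms}
\label{sec:spec}

We now define the homomorphism which detects our classes, and give a
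criterion for it to be non-zero on a free abelian subgroup.

Put $\Gamma_A=G^\ad(A[1/\pi])$, and let $C_\bullet(X)$ be the oriented
simplicial chain complex. Let $\cC$ be the quotient of the coinvariants
$C_r(X)_{\Gamma_A}$ by the torsion subgroup. This is a free abelian
group. Up to signs, it has a basis consisting of the $\Gamma_A$-orbits of
those chambers whose stabilizer preserves their orientation. The
\emph{support} of an element of $\cC$ is the union of the finitely many
orbits which occur in it.

\begin{definition}
Let $\Gamma\to\Gamma_A$ be a group homomorphism and let $P_\bullet$ be a
free resolution of $\Z$ over $\Z[\Gamma]$. Since $X$ is contractible,
there is an equivariant chain map $P_\bullet\to C_\bullet(X)$ over $\Z$,
unique up to homotopy. Since $\dim X=r$, it induces a homomorphism
\[
\spe:H_r(\Gamma)\longrightarrow\cC,
\]
which we call the \emph{specialization homomorphism}. An element of $\cC$
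is \emph{unramified at $\fn$} if all vertices of the chambers in its
support are integral at $\fn$, and \emph{ramified at $\fn$} otherwise.
\end{definition}

The specialization is natural in $\Gamma$. By Lemma \ref{lem:integral},
integrality is constant on $\Gamma_A$-orbits, and we obtain the following
finite support property.

\begin{lemma}
\label{lem:support}
For every subgroup of $\cC$ of finite rank there is
$a\in A\setminus\pi A$ such that all elements of the subgroup are
unramified at all points not containing $a$.
\end{lemma}

\begin{proof}
The subgroup is supported on finitely many orbits. Apply Lemma
\ref{lem:integral}(2) to one chamber in each of them and multiply the
resulting elements.
\end{proof}

\begin{proposition}
\label{prop:criterion}
Let $\cA$ be an apartment of $X$ with affine coordinates $a_1,\dots,a_r$
whose integer level sets are walls. Assume that there are integers
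$e\geq1$ and $M_j>4e$, and points $\fn_{j,\epsilon}$ for $1\leq j\leq r$
and $\epsilon\in\{1,2\}$, such that for $z\in\cA$
\begin{equation}
\label{eq:strips}
z\notin X_{\fn_{j,\epsilon}}\quad\Longleftrightarrow\quad
a_j(z)\in(0,2\epsilon e)+M_j\Z .
\end{equation}
Let $\Lambda=\Z^r\to\Gamma_A$ be a homomorphism under which a basis of
$\Lambda$ acts on $\cA$ by linearly independent translations, and let
$[\Lambda]$ generate $H_r(\Lambda)$. Then $\spe[\Lambda]$ is ramified at
each $\fn_{j,\epsilon}$.
\end{proposition}

\begin{proof}
Orient $\cA$ by its coordinates. The complex $C_\bullet(\cA)$ is a free
resolution of $\Z$ over $\Z[\Lambda]$. Hence $\pm\spe[\Lambda]$ is the sum
of the positively oriented chambers of $\cA$, one from each
$\Lambda$-orbit.

For $0\leq k\leq r$, the set $E_k=\{a_{k+1}=\dots=a_r=0\}$ is a
$k$-dimensional subcomplex of $\cA$. Put $C_0=E_0$, and let $C_k$ be the
$k$-simplex of $E_k$ which has the face $C_{k-1}$ and lies on the side
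$a_k\geq0$. The chamber $C=C_r$ has vertices $z_0,\dots,z_r$ with
\[
a_j(z_i)=0\quad(i<j),\qquad a_j(z_j)>0.
\]
It follows that $0\leq a_j\leq1$ on $C$, and that $(z_0,\dots,z_r)$ is
positively oriented. For both values of $\epsilon$, a point $z\in C$ is
integral at $\fn_{j,\epsilon}$ if and only if $a_j(z)=0$. In particular,
$z_j$ is not integral at $\fn_{j,\epsilon}$.

Let $g\in\Gamma_A$ satisfy $gC\subseteq\cA$. For each $j$ there is an
integer $k_j$ with $k_j\leq a_j\leq k_j+1$ on $gC$. The interior points of
$gC$ are not integral at $\fn_{j,1}$, so $k_j$ is congruent modulo $M_j$
to one of $0,\dots,2e-1$. The vertex $gz_0$ is integral at $\fn_{j,2}$, so
$[k_j,k_j+1]$ is not contained in $(0,4e)+M_j\Z$. Together, these
conditions force $k_j\equiv0$. Thus a point of $gC$ is integral at
$\fn_{j,2}$ if and only if $a_j$ takes the value $k_j$ on it. We conclude
that
\[
a_j(gz_i)=k_j\quad(i<j),\qquad a_j(gz_j)>k_j .
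\]
The matrix $(a_j(gz_i)-a_j(gz_0))_{1\leq i,j\leq r}$ is therefore
triangular with positive diagonal, and $(gz_0,\dots,gz_r)$ is positively
oriented.

The case $gC=C$ shows that the orbit of $C$ is a basis element of $\cC$.
The general case shows that its coefficient in $\pm\spe[\Lambda]$ is the
number of $\Lambda$-orbits of chambers of $\cA$ which are conjugate to $C$
under $\Gamma_A$. This number is positive.
\end{proof}

\section{A torus over a polynomial ring}
\label{sec:torus}

In this section, we construct a homomorphism $\Z^r\to G(U)$, where
\[
U=\Z[s,t,\eta,y],
\]
and show that it satisfies the criterion of Proposition
\ref{prop:criterion} after suitable substitutions.

\subsection{Reduction to special linear groups}
The root system of $G$ has a closed subsystem of rank $r$ whose components
are all of type $A$. This follows from the inclusions
\begin{gather*}
B_r\supset D_r,\qquad C_r\supset rA_1,\qquad
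D_r\supset D_2+D_{r-2}\quad(r\geq4),\\
G_2\supset A_2,\qquad F_4\supset D_4,\qquad E_6\supset3A_2,\qquad
E_7\supset A_7,\qquad E_8\supset A_8,
\end{gather*}
together with $D_2=2A_1$ and $D_3=A_3$. We fix such a subsystem. It gives
a homomorphism of group schemes over $\Z$
\[
\iota:G'=SL_{n_1}\times\dots\times SL_{n_l}\longrightarrow G,\qquad
\sum_i(n_i-1)=r,
\]
which restricts to an isogeny of maximal tori and identifies the root
subgroups of $G'$ with root subgroups of $G$. By the facts in Section
\ref{sub:review}, the formula $gz\mapsto\iota(g)z$, $z\in\cA_0$, defines an
equivariant map from the building of $G'(K)$ to $X$. It maps each
apartment affinely and bijectively onto an apartment, and it maps walls to
walls.

Let $\Pi$ be the set of the roots $\chi_j-\chi_n$, $1\leq j<n$, of all the
factors $SL_n$ of $G'$, where $\chi_1,\dots,\chi_n$ are the diagonal
entries. These are $r$ linearly independent roots of $G$.

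\subsection{The matrices}

\begin{construction}
\label{const:torus}
Put $w=st$ and $U_+=\Z[w,t,\eta,y]\subset U$, and define
\[
h=\eta^{r+1}w\prod_{k=1}^{r}(w^k-1),\qquad
x_i=1+hx_1\cdots x_{i-1}\quad(1\leq i\leq 2r).
\]
The elements $h,x_1,\dots,x_{2r}$ are pairwise comaximal in $U_+$. We
relabel the $x_i$ as $x_{\alpha,\epsilon}$ with $\alpha\in\Pi$ and
$\epsilon\in\{1,2\}$.

For each factor $SL_n$ of $G'$, use the Chinese remainder theorem to
choose $\beta_1,\dots,\beta_n\in w^3U_+$ which satisfy the following
congruences for every $x=x_{\alpha,\epsilon}$.
\begin{itemize}
\item[(a)] If $\alpha=\chi_j-\chi_n$ belongs to this factor, then modulo
$x^2$
\begin{gather*}
\beta_j\equiv t^\epsilon+xy,\qquad \beta_k\equiv w^k\quad(k\neq j,n),\\
\beta_n\cdot h\prod_{k\neq j,n}w^k\equiv t^{3n-2\epsilon}(t^\epsilon-xy).
\end{gather*}
\item[(b)] If $\alpha$ belongs to another factor, then $\beta_k\equiv w^k$
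modulo $x$ for all $k$.
\end{itemize}
Let $f$ be the product of the elements $x^2$ occurring in (a). Put
\[
b_i=\beta_i/t^3\in U,\qquad
P(\lambda)=h\prod_{i=1}^n(\lambda+b_i)-1 .
\]
For $1\leq j<n$, let $u_j$ be the matrix of multiplication by
$(\lambda+b_j)/(\lambda+b_n)$ on $(\Frac U)[\lambda]/(P)$ in the basis
$f,\eta\lambda,\eta^2\lambda^2,\dots,\eta^{n-1}\lambda^{n-1}$.
\end{construction}

By (a), we have
\begin{equation}
\label{eq:product}
h\beta_1\cdots\beta_n\equiv t^{3n}\pmod{fU_+}.
\end{equation}

\begin{lemma}
\label{lem:matrices}
The $u_j$ are commuting elements of $SL_n(U,\eta U)$.
\end{lemma}

\begin{proof}
The norm of $\lambda+b_i$ is $(-1)^nP(-b_i)/h=(-1)^{n+1}/h$. It does not
depend on $i$, so $u_j$ is defined and has determinant $1$. The $u_j$
commute by construction.

In $U$, the element $t$ divides $h$, so it is invertible modulo $f$. By
\eqref{eq:product}, $f$ divides $P(0)$. In particular $b_n$ is invertible
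modulo $f$. For $q\in U[\lambda]$ of degree less than $n$, the class
$q/(\lambda+b_n)$ is represented by the polynomial
\[
q'=\frac{q+q(-b_n)P}{\lambda+b_n}
=\frac{q-q(-b_n)}{\lambda+b_n}+h\,q(-b_n)\prod_{i<n}(\lambda+b_i)
\in U[\lambda],
\]
which again has degree less than $n$. The first expression shows that $f$
divides $q'(0)$ if it divides $q(0)$. Therefore multiplication by
$(b_j-b_n)/(\lambda+b_n)$ has a matrix $(m_{ik})_{0\leq i,k<n}$ over $U$ in
the basis $f,\lambda,\dots,\lambda^{n-1}$. The second expression shows
that $h$ divides $m_{ik}$ for $i\geq k$. The entries of $u_j-1$ are
$\eta^{k-i}m_{ik}$, and they lie in $\eta U$ because $\eta^n$ divides $h$.
\end{proof}

Taking all factors together and applying $\iota$, we obtain a homomorphism
\[
\Lambda=\Z^r\longrightarrow G(U,\eta U).
\]
For a ring homomorphism $\varphi$ defined on $U$, we write
$\varphi_*[\Lambda]$ for the resulting image of a fixed generator of
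$H_r(\Lambda)$.

\subsection{The apartment of the torus}

\begin{proposition}
\label{prop:ramified}
Let $(A,\pi)$ be a regular divisor and $\varphi:U\to A[1/\pi]$ a ring
homomorphism. Assume the following.
\begin{enumerate}
\item $\varphi(U_+)\subseteq A$, and $\varphi(t)\in\pi^eA^\times$ for some
$e\geq1$.
\item For all $\alpha\in\Pi$ and $\epsilon\in\{1,2\}$, we are given a
point $\fn_{\alpha,\epsilon}$ which is minimal over
$(\pi,\varphi(x_{\alpha,\epsilon}),\varphi(y))$.
\end{enumerate}
Then $\spe(\varphi_*[\Lambda])$ is ramified at each
$\fn_{\alpha,\epsilon}$.
\end{proposition}

\begin{proof}
We omit $\varphi$ from the notation. At the point $\fn_{\alpha,\epsilon}$,
the elements $\pi,x_{\alpha,\epsilon},y$ form a system of parameters of
$O$, while $h$ and all the other $x_i$ are units. Consequently $\eta$, $w$
and the differences $w^k-w^{k'}$, $1\leq k'<k\leq r+1$, are units of $O$.
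Moreover, $h$ and all $x_i$ have valuation zero. In Steps 1 to 3 we fix a
factor $SL_n$ and put $M=3ne$.

\emph{Step 1: the apartment.} Put $\mu=t^3\lambda$ and
\[
Q(\mu)=\prod_{i=1}^n(\mu+\beta_i)-t^{3n}/h .
\]
The basis in Construction \ref{const:torus} identifies $K^n$ with
$K[\mu]/(Q)$, and $u_j$ is multiplication by
$(\mu+\beta_j)/(\mu+\beta_n)$.

The $\beta_i$ are pairwise incongruent modulo $\pi$. To see this, look at
a point for which the congruences (a) hold. All differences other than
$\pm(\beta_j-\beta_n)$ are units there. The remaining difference is
congruent to $xy$ modulo $(\pi,x^2)$, and $xy\notin(\pi,x^2)$ since
$\pi,x,y$ is a regular sequence.

By Hensel's lemma, $Q$ has roots $\rho_i\in\fo$ with
$\rho_i\equiv-\beta_i$ modulo $\pi$, and
$\fo[\mu]/(Q)=\bigoplus_i\fo\varepsilon_i$ for the corresponding
idempotents $\varepsilon_i$. The equation $Q(\rho_i)=0$ gives
\begin{equation}
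\label{eq:valuations}
v(\rho_i+\beta_i)=M,\qquad v(\rho_i+\beta_k)=0\quad(k\neq i).
\end{equation}
Consider the apartment with vertices $\bigoplus_i\pi^{m_i}\fo\varepsilon_i$.
For $\alpha=\chi_j-\chi_n$ we give it the coordinate $a_\alpha=m_j-m_n$. By
\eqref{eq:valuations}, $u_j$ adds $M$ to $m_j$ and subtracts $M$ from
$m_n$. These $n-1$ translations are linearly independent.

Now let $\fn=\fn_{\alpha,\epsilon}$ be any of the given points, and put
$x=x_{\alpha,\epsilon}$. By \eqref{eq:product}, $f$ divides $Q(0)$ in $O$.
So the ideal $N=(f,\mu)$ of $O[\mu]/(Q)$ has the $O$-basis
$f,\mu,\dots,\mu^{n-1}$. Since $\eta$ and $t$ are units of $B$, we have
$N[1/\pi]=B^n$ inside $K^n$.

\emph{Step 2: $\alpha$ belongs to another factor.} By (b), the $\beta_i$
are distinct in the residue field of $O$. Hence $Q$ splits into comaximal
linear factors over the $\pi$-adically complete ring $O$. Also $f$ is a
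unit. So $\varepsilon_1,\dots,\varepsilon_n$ is a basis of $B^n$.

\emph{Step 3: $\alpha=\chi_j-\chi_n$ belongs to our factor.} By (a) and
Hensel's lemma we have a factorization
\[
Q=Q_0\cdot\prod_{k\neq j,n}(\mu-\rho_k)
\]
into comaximal monic factors over $O$, where the $\rho_k$ are units of
$O$. Accordingly,
\[
N=N_0\oplus\bigoplus_{k\neq j,n}O\varepsilon_k ,
\]
where $N_0$ is the ideal $(x^2,\mu)$ of $O[\mu]/(Q_0)$. Put
$\tau=t^\epsilon$. Since $x^2$ divides both $Q_0(0)$ and
$\beta_j-\tau-xy$, the module $N_0$ has the basis
\[
x^2,\qquad \mu'=\mu+\beta_j-\tau-xy .
\]
We use it to identify $K\varepsilon_j\oplus K\varepsilon_n$ with $K^2$. As
$v(x)=0$, this identifies $\fo\varepsilon_j\oplus\fo\varepsilon_n$ with
$\fo^2$.

Let $g$ be the matrix of $\mu+\beta_j$ on $N_0$. The identity
\[
(\mu+\beta_j)\cdot x^2=(\tau+xy)\cdot x^2+x^2\cdot\mu'
\]
shows that the first column of $g$ is the vector $\gamma$ of Lemma
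\ref{lem:cohn}. The determinant of $g$ is $Q_0(-\beta_j)$. It differs from
$Q(-\beta_j)=-t^{3n}/h$ by a unit of $O$, so $g\in GL_2(B)$.

For $i\in\Z$ put $L_i=\pi^i\fo\varepsilon_j\oplus\fo\varepsilon_n$, and let
$\ell:\R\to\cT$ be the line with $\ell(i)=[L_i]$. By
\eqref{eq:valuations} we have $gL_i=L_{i+M}$. In particular
$\gamma\in L_M$. Since $\gamma\notin\pi L_0$, it follows that
$L_i=\fo\gamma+\pi^i\fo^2$ for $0\leq i\leq M$. We apply Lemma
\ref{lem:cohn} with $d=\epsilon e$, noting that $2d<M$, and translate by
the powers of $g$. This proves:
\begin{itemize}
\item[($*$)] the lattice $L_i$ is not free at $\fn$ if
$i\in(0,2\epsilon e)+M\Z$, and $\ell(c)\in\cT_\fn$ for all real
$c\notin(0,2\epsilon e)+M\Z$.
\end{itemize}
Both assertions remain true if we replace $x^2,\mu'$ by another $B$-basis
of $N_0[1/\pi]$.

\emph{Step 4: conclusion.} Let $\cA\subseteq X$ be the image of the product
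of the apartments from Step 1. The functions $a_\alpha$, $\alpha\in\Pi$, are
affine coordinates on $\cA$ whose integer level sets are walls. The basis
of $\Lambda$ acts by linearly independent translations.

Fix $\fn=\fn_{\alpha,\epsilon}$. Choose $k\in G'(B)$ whose columns are the
bases found in Steps 2 and 3. Here the basis of $N_0[1/\pi]$ is placed in
columns $j$ and $n$, and one column in each factor is rescaled by a unit of
$B$ to make the determinant $1$. With respect to these columns $j$ and $n$,
choose $m\in SL_2(K)$ whose columns span $K\varepsilon_j$ and
$K\varepsilon_n$. Then every $z\in\cA$ has the form
\[
z=\iota(k)\iota_\alpha(m)z_0\quad\text{with } z_0\in\cA_0,
\qquad\text{and}\qquad m\cdot\alpha(z_0)=\ell(a_\alpha(z)).
\]
For vertices of the building of $G'$, the last equality follows by
intersecting the lattice with $K\varepsilon_j\oplus K\varepsilon_n$. It
extends to all points because both sides are affine.

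Since $\iota(k)$ preserves $X_\fn$, we can apply Lemma \ref{lem:root}. If
$a_\alpha(z)$ is not in $(0,2\epsilon e)+M\Z$, then $z\in X_\fn$ by ($*$).
Otherwise, the smallest closed simplex containing $\ell(a_\alpha(z))$ has a
non-free vertex, because $2\epsilon e\geq2$, and so $z\notin X_\fn$. This is
condition \eqref{eq:strips}. As $M\geq6e$, Proposition
\ref{prop:criterion} finishes the proof.
\end{proof}

\section{On the failure of finiteness properties}
\label{sec:failure}

We can now compare Lemma \ref{lem:support} with Proposition
\ref{prop:ramified}. It remains to find a divisor with enough points.

\begin{lemma}
\label{lem:divisor}
Let $D$ be a polynomial ring in finitely many variables over $\Z$ or over a
field. Let $S$ be a finitely generated $D[s,t]$-algebra containing the
polynomial ring $D[s,t]$, and put $w=st$. Then there are a regular divisor
$(A,\pi)$ with $D[w,t]\subseteq A$ and a $D[s,t]$-homomorphism
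$S\to A[1/\pi]$ with the following properties.
\begin{enumerate}
\item $t\in\pi^eA^\times$ for some $e\geq1$.
\item For each $a\in A\setminus\pi A$ there is a non-zero $\theta\in D[w]$
such that, for every prime $\fq\subset D[w]$ of height two with
$\theta\notin\fq$, there is a point $\fn$ with $a\notin\fn$ which lies over
$\fq$ and is minimal over $\pi A+\fq A$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Nullstellensatz, $S$ has a $D[s,t]$-homomorphism to a finite
extension $F$ of $\Frac D[s,t]$. Let $\tilde A$ be the integral closure of
$D[w,t]$ in $F$. It is finite over $D[w,t]$, and the image of $S$ lies in
$\tilde A[1/\delta]$ for some non-zero $\delta\in\tilde A$. Choose a prime
$\fp$ of $\tilde A$ over $(t)$. It has height one, so $\tilde A_\fp$ is a
discrete valuation ring. Let $\pi\in\tilde A$ be a uniformizer.

The regular locus of $\tilde A/\fp$ is open and non-empty. We can therefore
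find $a_0\in\tilde A\setminus\fp$ such that $A=\tilde A[1/a_0]$ has the
following properties: $\fp A=\pi A$, the ring $A/\pi A$ is regular, and
both $t$ and $\delta$ are units times powers of $\pi$. This gives (1) and
the map $S\to A[1/\pi]$.

For (2) we may assume $a\in\tilde A$. The domain $\tilde A/\fp$ is finite
over $D[w]$, so the class of $a_0a$ divides a non-zero $\theta\in D[w]$. A
prime of $\tilde A/\fp$ over $\fq$ does not contain $a_0a$. It is minimal
over $\fq$, and it has height two by the going-down theorem. The
corresponding prime of $A$ is the required point.
\end{proof}

\begin{theorem}
\label{thm:homology}
Let $k$ be $\Z$ or a field, and let $\psi:R\to S$ be a homomorphism of
finitely generated $k$-algebras. Assume that $S$ is a domain and that
$\dim\psi(R)\geq3$. Let $I\subseteq R$ be an ideal with $\psi(I)\neq0$.
\begin{enumerate}
\item The classes $\varphi_*[\Lambda]\in H_r(G(R,I))$, for
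$\varphi:U\to R$ with $\varphi(\eta)\in I$, generate a subgroup whose image
in $H_r(G^\ad(S))$ has infinite rank.
\item If $G(R,I)\to G^\ad(S)$ factors through a group $\Gamma$, then
$H_r(\Gamma)$ has a free abelian direct summand of infinite rank.
\end{enumerate}
\end{theorem}

\begin{proof}
The image $k_0$ of $k$ in $S$ is $\Z$ or a field. Choose a transcendence
basis of $\psi(R)$ over $k_0$, and call two of its members $s$ and $t$. Let
$D$ be the polynomial ring over $k_0$ in the other members. Then
$\dim D\geq1$, so $D$ has infinitely many non-associate prime elements. Let
$(A,\pi)$ be given by Lemma \ref{lem:divisor}.

We claim that the specializations of the classes in (1) generate a subgroup
of $\cC$ of infinite rank. Suppose not. Let $a$ be the element provided by
Lemma \ref{lem:support}, and let $\theta$ be as in Lemma
\ref{lem:divisor}(2). For an element of $D[w,t]$, a bar will denote its
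reduction modulo $t$.

As $\psi(R)$ is algebraic over $D[s,t]$, the ideal $\psi(I)$ contains a
non-zero element of $D[s,t]\subset D[w][t^{\pm1}]$. Multiplying by a power
of $t$ or of $s=w/t$, we can make its $t$-adic order zero. After a further
multiplication by $\theta$, we have an element
\[
\eta\in\psi(I)\cap D[w,t]\qquad\text{with}\qquad
0\neq\bar\eta\in\theta D[w].
\]
Define $h$ and the $x_i$ in $D[w,t]$ by the formulas of Construction
\ref{const:torus}, which do not involve $y$. Then choose a prime element
$y\in D$ which does not divide the leading coefficient of $\bar h\in D[w]$.
Each $\bar x_i$ has positive degree modulo $y$. Hence there is a prime
$\fq_i$ of $D[w]$ which is minimal over $(\bar x_i,y)$, and it has height
two. Since $\bar x_i\equiv1$ modulo $\theta$, we have $\theta\notin\fq_i$.
Lemma \ref{lem:divisor} now yields points $\fn_i$ which are minimal over
$(\pi,x_i,y)$ and do not contain $a$.

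Lift $s,t,y$ to $R$ and $\eta$ to $I$. This defines $\varphi:U\to R$, and
the composite $U\to A[1/\pi]$ satisfies the hypotheses of Proposition
\ref{prop:ramified}. So $\spe(\varphi_*[\Lambda])$ is ramified at the
$\fn_i$. This contradicts the choice of $a$, and the claim is proved.

Part (1) follows at once. In part (2), the image of
$\spe:H_r(\Gamma)\to\cC$ has infinite rank by the claim. It is free, being
a subgroup of a free abelian group, and therefore it splits off.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1) and (2)]
For (1), take $I=R$, $\Gamma=G(R)$ and $S=R/\fp$, where $\fp$ is a minimal
prime with $\dim R/\fp\geq3$. For (2), suppose that $\Gamma$ is of type
$FP_r$. Then it is finitely generated, so $\Gamma\subseteq G(S)$ for a
finitely generated ring $S$ with $R\subseteq S\subseteq\Omega$. By Theorem
\ref{thm:homology}, $H_r(\Gamma)$ is not finitely generated, which is a
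contradiction.
\end{proof}

\begin{corollary}
Let $R=\Z[z_1^{\pm1},\dots,z_d^{\pm1}]$ with $d\geq2$, or
$R=\F_q[z_1^{\pm1},\dots,z_d^{\pm1}]$ with $d\geq3$. Then $SL_3(R)$ is
finitely generated but not finitely presented. It is not contained in any
finitely presented subgroup of $SL_3(\Omega)$, for any field
$\Omega\supseteq R$.
\end{corollary}

\begin{proof}
By \cite{suslin}, $SL_3(R)$ is generated by elementary matrices, and hence
it is finitely generated. A finitely presented group is of type $FP_2$, so
the rest follows from Theorem \ref{thm:main}(2).
\end{proof}

\section{On automorphisms of free metabelian groups}
\label{sec:metabelian}

In this section, we prove part (3) of Theorem \ref{thm:main}. The group
$\Aut(\Phi_n)$ acts semilinearly and does not preserve our valuation. We
therefore need a version of Lemma \ref{lem:support} which is uniform under
all monomial changes of variables.

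\subsection{The action on the commutator subgroup}
Let $n\geq3$, $G=SL_{n-1}$ and $r=n-2$. Let
$R=\Z[z_1^{\pm1},\dots,z_n^{\pm1}]$ be the group ring of the abelianization
of $\Phi_n$, and put $\sigma_i=z_i-1$. Define $\partial:R^n\to R$ by
$\partial e_i=\sigma_i$. The Magnus embedding identifies $\Phi_n$ with the
group of pairs $(m,z)\in R^n\rtimes\Z^n$ satisfying $\partial m=z-1$, and
the commutator subgroup with $W=\ker\partial$, cf.\ \cite{bachmuth}. The
module $W[1/\sigma_n]$ is free with basis
\[
c_i=\sigma_ne_i-\sigma_ie_n\in W\qquad(1\leq i<n).
\]
An automorphism $\gamma$ of $\Phi_n$ induces a monomial automorphism
$\bar\gamma$ of $R$, and it acts $\bar\gamma$-semilinearly on $W$. Let
$\IA(\Phi_n)$ be the kernel of $\gamma\mapsto\bar\gamma$.

A matrix $g\in G(R,\sigma_nR)$ defines an automorphism of $R^n$ by
\[
e_n\mapsto e_n,\qquad
e_j\mapsto e_j+\sum_i\frac{(g-1)_{ij}}{\sigma_n}\,c_i\quad(j<n).
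\]
This automorphism preserves $\partial$ and acts on the $c_i$ by $g$. So the
inclusion of the congruence subgroup factors as
\begin{equation}
\label{eq:ia}
G(R,\sigma_nR)\longrightarrow\IA(\Phi_n)\longrightarrow
GL_{n-1}(R[1/\sigma_n]).
\end{equation}

The module $\Hom_R(\bigwedge^{n-1}W,R)$ is reflexive of rank one over a
factorial ring, so it is free. Let $\omega$ be a generator. Transporting
$\omega$ by an automorphism $\gamma$ gives another generator, and therefore
\begin{equation}
\label{eq:omega}
\omega(\gamma m_1,\dots,\gamma m_{n-1})\in
R^\times\cdot\bar\gamma\bigl(\omega(m_1,\dots,m_{n-1})\bigr).
\end{equation}
Up to a unit of $R[1/\sigma_n]$, the form $\omega$ is the determinant with
respect to the $c_i$.

\subsection{Membranes}
For a finite spanning set $Y\subset K^{n-1}$, let $X(Y)$ be the full
subcomplex of $X$ on the classes of the lattices generated by scalar
multiples of elements of $Y$. These are the membranes of Keel and Tevelev
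\cite{keel:tevelev}. The next lemma is well known, and we include the short
proof.

\begin{lemma}
\label{lem:membrane}
The complex $X(Y)$ is contractible. Each of its vertices lies in the
apartment of a basis contained in $Y$.
\end{lemma}

\begin{proof}
The second statement is Nakayama's lemma. For the first, note that the set
of lattices in question is closed under sums. Fix one of them, say $L_0$.
Represent each vertex by the smallest lattice $L\supseteq L_0$ in its
class, and filter $X(Y)$ by the length of $L/L_0$. The representatives of
adjacent vertices are strictly comparable. If $L\neq L_0$, the neighbours
of smaller length are the lattices $L'$ of $X(Y)$ with
$\pi L+L_0\subseteq L'\subsetneq L$. They span a cone with apex
$\pi L+L_0$. So no step of the filtration changes the homotopy type.
\end{proof}

\subsection{Failure of the finiteness property}

\begin{theorem}
\label{thm:metabelian}
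Let $n\geq3$. Then $H_{n-2}(\IA(\Phi_n))$ has a free abelian direct summand
of infinite rank, and $\Aut(\Phi_n)$ is not of type $FP_{n-2}$.
\end{theorem}

\begin{proof}
The first statement follows from \eqref{eq:ia} and Theorem
\ref{thm:homology}. For the second, we use the regular divisor
\[
A=\Z[z_1^{\pm1},\dots,z_{n-1}^{\pm1},z_n,1/\sigma_n],\qquad\pi=z_n .
\]
Then $A[1/\pi]=R[1/\sigma_n]$, so that $\spe$ is defined on
$H_r(\IA(\Phi_n))$. Suppose that $\Gamma=\Aut(\Phi_n)$ is of type $FP_r$.

\emph{Step 1: finitely many determinants control all specializations.} The
standard resolution of $\Gamma$ has as $\Z$-basis the tuples
$\underline\gamma=(\gamma_0,\dots,\gamma_k)$ of elements of $\Gamma$. Let
$Y(\underline\gamma)\subset W\subset K^{n-1}$ be the set of all
$\gamma_ic_j$. By Lemma \ref{lem:membrane}, the complexes
$X(Y(\underline\gamma))$ form an $\IA(\Phi_n)$-equivariant acyclic carrier.
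Hence there is an $\IA(\Phi_n)$-equivariant chain map from the standard
resolution to $C_\bullet(X)$ which is compatible with the augmentations and
sends $\underline\gamma$ to a chain in $X(Y(\underline\gamma))$.

By assumption, $\Z$ has a free resolution $P_\bullet$ over $\Z[\Gamma]$ with
$P_r$ finitely generated. Map it $\Gamma$-equivariantly to the standard
resolution. The image of $P_r$ involves only the $\Gamma$-translates of
finitely many tuples. Let $Y\subset W$ be the union of the sets
$Y(\underline\gamma)$ for these tuples. Since $P_\bullet$ is also free over
$\IA(\Phi_n)$, we may use it to compute $\spe$. It follows that every
element of $\spe(H_r(\IA(\Phi_n)))$ is represented by a chain in
$\bigcup_{\gamma\in\Gamma}X(\gamma Y)$.

Let $\mathcal D\subset R$ be the finite set of non-zero values of $\omega$
on tuples from $Y$. Call a point $\fn$ \emph{good} if $\bar\gamma(\Delta)$
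is a unit of $B_\fn$ for all $\Delta\in\mathcal D$ and all
$\gamma\in\Gamma$. If $\fn$ is good, then by \eqref{eq:omega} every
$K$-basis contained in some $\gamma Y$ is a basis of $B_\fn^{n-1}$. By
Lemma \ref{lem:membrane}, all elements of $\spe(H_r(\IA(\Phi_n)))$ are
therefore unramified at all good points.

\emph{Step 2: a supply of good points.} The \emph{width} of a non-zero
Laurent polynomial in a variable is the difference between the largest and
the smallest exponent of that variable. Let $d\geq1$ bound the widths of
all $\Delta\in\mathcal D$ in all variables. Let $p$ be a prime number which
divides none of their non-zero coefficients. Let $q\in\Z[z_1]$ be monic of
degree greater than $d$ and irreducible modulo $p$. We claim that the point
$\fn=(z_n,p,q(z_1))$ is good.

The element $\bar\gamma(\Delta)$ is a unit of $B_\fn$ if its part of lowest
degree in $z_n$ is not divisible by $q(z_1)$ modulo $p$. This part equals
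$\bar\gamma(\Delta')$, where $\Delta'$ is a non-empty sum of terms of
$\Delta$. Modulo $p$, the polynomial $\Delta'$ is non-zero and has width at
most $d$ in every variable. On the other hand, $\bar\gamma^{-1}(z_1)$ is a
non-trivial monomial, so $q(\bar\gamma^{-1}(z_1))$ has width greater than
$d$ modulo $p$ in some variable. Widths add under multiplication, and so
$q(\bar\gamma^{-1}(z_1))$ does not divide $\Delta'$ modulo $p$. This proves
the claim.

\emph{Step 3: a class ramified at a good point.} Put
$\theta=\prod_{k=1}^d(z_1^{p^k}-z_1)$ and define $\varphi:U\to R$ by
\[
s\mapsto z_1/z_n,\qquad t\mapsto z_n,\qquad
\eta\mapsto\sigma_n\theta,\qquad y\mapsto p .
\]
Then $\varphi(w)=z_1$. The reduction $\bar x_i\in\Z[z_1]$ of $\varphi(x_i)$
modulo $z_n$ is non-constant, has leading coefficient $\pm1$, and is
congruent to $1$ modulo $\theta$. Let $q_i$ be a monic lift of an
irreducible factor of $\bar x_i$ modulo $p$. It is prime to $\theta$ modulo
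$p$, so its degree exceeds $d$. Thus $\fn_i=(z_n,p,q_i(z_1))$ is a good
point, and it is minimal over $(\pi,\varphi(x_i),p)$.

By \eqref{eq:ia}, $\varphi_*[\Lambda]$ defines a class in
$H_r(\IA(\Phi_n))$. By Proposition \ref{prop:ramified}, its specialization
is ramified at the $\fn_i$. This contradicts Step 1.
\end{proof}

\begin{remark}
For $n=3$, Theorem \ref{thm:metabelian} recovers the result of
\cite{bm:three}. For $n=4$, it shows together with \cite{bm:four} that
$\Aut(\Phi_4)$ is finitely generated but not of type $FP_2$.
\end{remark}

\section{The change-of-topology morphism in degree
\texorpdfstring{$r$}{r}}
\label{sec:cot}

We end by observing that our classes, like those of \cite{hw}, are
invisible to $\mathbb{A}^1$-invariant homology. Let $R[\Delta^\bullet]$ be
the simplicial ring of polynomial functions on the algebraic simplices
over $R$.

\begin{proposition}
Let $R$ be a ring of Krull dimension at least $3$ which is finitely
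generated over $\Z$ or over a field. Then the kernel of the
change-of-topology morphism
\[
H_r(G(R),\Z)\longrightarrow H_r(BG(R[\Delta^\bullet]),\Z)
\]
has infinite rank.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:homology}(1), the classes $\varphi_*[\Lambda]$ for
$\varphi:U\to R$ generate a subgroup of infinite rank. Write
$R[\Delta^1]=R[\zeta]$, and let $\varphi':U\to R[\zeta]$ be obtained from
$\varphi$ by replacing $\varphi(\eta)$ with $\zeta\varphi(\eta)$. The
resulting homomorphism $\Lambda\to G(R[\zeta])$ is the original one at
$\zeta=1$. It is trivial at $\zeta=0$, by Lemma \ref{lem:matrices}. The two
face maps $H_r(G(R[\Delta^1]))\to H_r(G(R))$ agree after composition with
the change-of-topology morphism, so $\varphi_*[\Lambda]$ lies in its
kernel.
\end{proof}

\end{document}
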